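\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\cS{\mathcal{S}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[A comparison principle for planar Ising models]{A comparison principle for planar Ising models and universality of crossing probabilities on arbitrary $s$-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact inequality between Ising models on unrelated planar graphs: in a rectangle cut out by four light-like planes, the FK crossing probability is a decreasing function of the surface that the $s$-embedding draws in Minkowski space. Universality follows with no assumption on angles, degrees or couplings. If the origami map is bounded by $\eta$, the Chelkak--Smirnov formula holds in rectangles with the optimal error $O(\eta)$ and absolute constants, hence uniformly over all critical doubly-periodic graphs. Crossing probabilities also converge when the limiting surface is merely $1$-Lipschitz, light-like parts included. The proof turns the fermionic observable into an exact solution of a fully nonlinear elliptic equation.
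\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}
Universality predicts that the large-scale behaviour of the critical planar Ising model does not depend on the underlying graph. After Smirnov's work on the square lattice \cite{Smi}, this was proved on isoradial graphs for fermions and crossing probabilities \cite{CS}, and for spin correlations \cite{CHI,CIM}. To go further, Chelkak \cite{Che} introduced $s$-embeddings, which draw a weighted planar graph as a surface in the Minkowski space $\R^{2,1}$. He proved the convergence of FK interfaces when this surface is flat and the tiles have uniformly bounded geometry. This covers the critical doubly-periodic graphs of \cite{CD}, for which Mahfouf \cite{MahSpin} then established the universality of spin correlations.

The principle behind this programme is that \emph{the scaling limit should depend only on the limiting surface}. It has been confirmed in several settings. Mahfouf obtained crossing estimates \cite{MahRSW} and the limit of full-plane fermions and energy correlations \cite{MahQC}. These results assume that the surface is uniformly space-like above the mesh size (condition \textsc{Lip}) and that exponentially thin tiles do not form large clusters (condition \textsc{Exp-Fat}). Park \cite{Park} proved the convergence of interfaces on maximal surfaces, and Chelkak and Wei \cite{CW} proved strong crossing estimates under bounded geometry. All these works use a regularity theory for $s$-holomorphic functions, which is the source of their hypotheses. Where a rate is given, it is an unspecified power of the mesh, with constants that depend on the local geometry \cite{Che}.

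Here we compare two Ising models directly. We show that for crossing probabilities of rectangles, the principle above is the limiting form of an inequality between finite graphs.

\subsection{The Ising model on an $s$-embedding}
An \emph{$s$-embedding} $\cS$ is a locally finite edge-to-edge tiling of a simply connected planar region by simple quadrilaterals, called \emph{quads}, in each of which the two pairs of opposite sides have the same total length. Quads need not be convex. The vertices are alternately black ($\bullet$) and white ($\circ$). The \emph{origami map} $\cQ$ is defined, up to a constant that we always fix, by
\[
\cQ(v^\bullet)-\cQ(v^\circ)=|\cS(v^\bullet)-\cS(v^\circ)|\qquad\text{on each edge }(v^\circ v^\bullet).
\]
It extends to a locally $1$-Lipschitz function which is linear on edges \cite{Che}. After truncation, its extreme values on each quad are attained at vertices. We write points of $\R^{2,1}$ as $(\zeta,t)$ with $\zeta=x+iy$, call $t$ the \emph{height}, and identify a vertex $v$ with $\Gamma_v=(\cS(v),\cQ(v))$.

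Spins live on white vertices. The two white vertices of a quad $z$ interact with the coupling $J_z$ given by
\begin{equation}\label{eq:coupling}
e^{-2J_z}=\tan\frac{\theta_z}{2},\qquad
\tan^2\theta_z=\frac{\sin\phi_{v_0^\bullet}\sin\phi_{v_1^\bullet}}{\sin\phi_{v_0^\circ}\sin\phi_{v_1^\circ}},\qquad \theta_z\in\Big(0,\frac\pi2\Big),
\end{equation}
where the $\phi_v$ are the half-angles of $z$. All positive couplings occur, and finite planar ferromagnets can be drawn in this way (see \cite{MahRSW}).

Fix $a,b>0$ and set
\[
R=[-a,a]\times[-b,b],\qquad B=[-a-b,a+b]^2 .
\]
Suppose that $\cS$ covers $B$. Among the white vertices in $B$, delete those with $|y|>b$. Merge the remaining ones with $x\le -a$ into a spin $\sigma_1$, and those with $x\geq a$ into a spin $\sigma_3$. Put $\rho_\cS(R)=\E[\sigma_1\sigma_3]$. This is the probability of a left-right FK crossing when the two vertical sides are wired, separately, and the horizontal sides are free. In this normalisation, the crossing formula of Chelkak and Smirnov reads as follows.

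\begin{theo}[{\cite[Theorem 6.1]{CS}}]\label{thm:CS}
On the critical square lattice, $\rho(R)\to\rho_*(a/b)$ as the mesh tends to $0$. The decreasing function $\rho_*:(0,\infty)\to(0,1)$ is defined by
\[
\frac{2\rho_*(r)}{1+\rho_*(r)^2}=k,\qquad r=\frac{K(\sqrt{1-k^2})}{K(k)},
\]
where $K$ is the complete elliptic integral of the first kind.
\end{theo}

\subsection{Main results}
The natural substitute for $R$ in $\R^{2,1}$ is the tetrahedron
\[
T=T(a,b)=\{|x|-a\le t\le b-|y|\},
\]
whose section at height $0$ is $R$. Its faces lie in the light-like planes $\Pi_j=\{\ell_j=0\}$, where
\[
\ell_1=t+x+a,\quad \ell_2=t-y-b,\quad \ell_3=t-x+a,\quad \ell_4=t+y-b .
\]
With $\eps_j=(-1)^{j+1}$ we have $T=\{\eps_j\ell_j\ge0\text{ for all }j\}$. The \emph{colour of $j$} is white for odd $j$ and black for even $j$. The four \emph{slanted edges} $T\cap\Pi_j\cap\Pi_{j+1}$ play the role of the corners of $R$.

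\begin{definition}\label{def:inscribed}
Let $\Omega$ be a finite union of quads with connected and simply connected interior. Suppose that its boundary, followed counterclockwise, reads $A_1,c_1,A_2,c_2,A_3,c_3,A_4,c_4$. Here the $c_j$ are single edges, called \emph{corner edges}, and the arc $A_j$ begins and ends with vertices of the colour of $j$. The vertices of $A_j$ of that colour are its \emph{anchors}. We say that $\Omega$ is \emph{inscribed in $T$} if, for each $j$, the anchors of $A_j$ lie on $\Pi_j$ and $\eps_j\ell_j\geq0$ at all vertices of the quads of $\Omega$ incident to them.

We merge the anchors of $A_1$ into a spin $\sigma_1$ and those of $A_3$ into a spin $\sigma_3$, and put $\rho(\Omega)=\E[\sigma_1\sigma_3]$.
\end{definition}

\begin{theo}[Comparison principle]\label{thm:comparison}
Let $\Omega$ and $\Omega'$ be inscribed in $T$, in two arbitrary $s$-embeddings. Assume that $\Omega'$ lies above $\Omega$ in the following sense.
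\begin{enumerate}[label=\textup{(\roman*)}]
\item For all vertices $(\zeta,t)$ of $\Omega$ and $(\zeta',t')$ of $\Omega'$, one has $t-t'\le|\zeta-\zeta'|$.
\item The vertices of $\Omega$ satisfy $t\le b-|y|$, and those of $\Omega'$ satisfy $t\ge |x|-a$.
\item Each corner edge of $\Omega'$ is entirely higher than the corresponding corner edge of $\Omega$.
\end{enumerate}
Then $\rho(\Omega')\le\rho(\Omega)$.
\end{theo}

Condition (i) holds if $\cQ\le\cQ'$ on $B$, and (ii) holds if both domains lie in $T$. The two graphs need have nothing in common, and their couplings are not ordered in any way. We show in Section \ref{sec:universality} that every fine enough $s$-embedding whose height stays inside $(-a,b)$ contains inscribed domains, after a subdivision that preserves the model. Placing a surface between two planes then gives the following.

\begin{theo}[Uniform universality]\label{thm:flat}
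Let $\cS$ be any $s$-embedding covering $B$. Assume that $|\cQ|\le\eta$ at the vertices of the quads meeting $B$, with $\eta\le\frac1{100}\min(a,b)$. Then
\begin{equation}\label{eq:flat}
\rho_*\Big(\frac{a+51\eta}{b-51\eta}\Big)\ \le\ \rho_\cS(R)\ \le\ \rho_*\Big(\frac{a-51\eta}{b+51\eta}\Big).
\end{equation}
\end{theo}

Every critical doubly-periodic graph has an $s$-embedding with periodic $\cQ$ \cite[Lemma 2.3]{Che}. Since $\cQ$ is $1$-Lipschitz, one can take for $\eta$ the covering radius of the period lattice. So in a rectangle of given shape whose sides are $n$ times this radius, in any orientation, the error is $O(1/n)$, \emph{with a constant that depends neither on the graph nor on the weights}. For the Ising model on a circle pattern \cite{Lis}, one can take for $\eta$ the largest radius. The order $\eta$ is optimal. Indeed, on the square lattice $\rho_\cS(R)$ stays constant while $a$ moves by a fraction of the mesh.

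We now turn to curved surfaces. Define $\rho_\cS(T)$ like $\rho_\cS(R)$, deleting the white vertices with $|y|>b-t$ and merging those with $x\le-a-t$, respectively $x\geq a+t$. Let $T_h=T+(0,h)=T(a-h,b+h)$. The \emph{mesh} of $\cS$ is the largest diameter of a quad meeting $B$. We write $\cS_n\to\vartheta$ if the $\cS_n$ cover $B$, their meshes $\delta_n$ tend to $0$, and $\cQ_n\to\vartheta$ uniformly on $B$.

\begin{theo}[Arbitrary surfaces]\label{thm:general}
Let $\vartheta:B\to(-a,b)$ be $1$-Lipschitz, and let $\mathcal I$ be the interval of those $h$ for which $\vartheta-h$ takes values in $(-a,b)$. Call $h\in\mathcal I$ \emph{regular} if each slanted edge of $T_h$ meets the graph of $\vartheta$ only once.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Sequences $\cS_n\to\vartheta$ exist. For all but countably many regular $h$, there is $\rho_\vartheta(h)\in(0,1)$ such that $\rho_{\cS_n}(T_h)\to\rho_\vartheta(h)$ along every such sequence.
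\item Suppose that $\vartheta$ has Lipschitz constant less than $1/\sqrt2$ on each side of the square $\{|x|+|y|=a+b\}$. Then every $h\in\mathcal I$ is regular, and for almost every $h$,
\[
|\rho_{\cS_n}(T_h)-\rho_\vartheta(h)|=O\big(\delta_n+\|\cQ_n-\vartheta\|_\infty\big).
\]
\end{enumerate}
\end{theo}

Regularity only involves $\vartheta$ on four segments. Elsewhere the surface may be light-like, for instance on an open set. Condition \textsc{Lip} then fails, and the Beltrami equation that describes the limit in \cite{Che,MahQC} degenerates. To our knowledge, no general convergence result was available in this regime.

\subsection{New ideas and strategy of the proof}
We identify $\R^{2,1}$ with the space of quadratic forms on $\R^2$, so that the edges of an $s$-embedding become forms of rank one. An $s$-holomorphic function $F$ then attaches to each vertex $v$ a polynomial with quadratic part $\Gamma_v$, and a polygon in the plane of values of $F$. For the four-point FK observable of an inscribed domain, these polygons do not overlap. The polynomials glue into a function $u$ which is $C^1$ outside three slits, and which on each polygon solves
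\begin{equation}\label{eq:pde}
2\partial\bar\partial u=\cQ(2\partial^2u)
\end{equation}
exactly. This equation is degenerate elliptic precisely because $\cQ$ is $1$-Lipschitz. The graph has disappeared from it and only the surface remains. Two different graphs thus give two functions on the same half-plane, and the maximum principle compares them. The crossing probability is read off from the values of $u$ on the slits. No regularity estimate is needed at any stage.

Several ingredients come from earlier work. Cuts along light-like planes are the special cuts of \cite[Section 5]{Che} and \cite{CW}, and our subdivisions are related to the surgeries of \cite{MahRSW,MahSpin}. As in \cite{MahSpin}, we identify the flat limit by applying the argument to the square lattice. Viewing an elliptic equation as a set of Hessians, and the corresponding maximum principle, is classical \cite{Sve,HL}. Piecewise quadratic solutions built from circle packings appear in work on the Abelian sandpile \cite{LPS}. We have not found the link with the Ising model, or the inequality itself, in the literature.

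Our results concern rectangles with alternating boundary conditions. We do not treat general domains, interfaces or bulk spin correlations.

\section{Notation and a short introduction to the $s$-embedding formalism}

\subsection{Minkowski space as a space of quadratic forms}
To $P=(\zeta,t)$ we attach the quadratic form
\[
P[p]=\tfrac12\big(t|p|^2+\Re(\zeta p^2)\big),\qquad p\in\C\cong\R^2,
\]
and we write $P[p,p']$ for its polarisation. It is positive definite if and only if $t>|\zeta|$. For an edge $c=(v^\circ v^\bullet)$, let $\cX(c)$ be a square root of $\cS(v^\bullet)-\cS(v^\circ)$. Then
\begin{equation}\label{eq:rankone}
\Gamma_{v^\bullet}-\Gamma_{v^\circ}=\lambda_c^2,\qquad\text{where }\lambda_c(p)=\Re[\cX(c)p].
\end{equation}
A choice of sign for $\lambda_c$ is called a \emph{lift} of $c$.

Put $\xi_j=e^{i\pi(j-1)/4}$ for $0\le j\le5$, so that $\xi_5=-\xi_1$ and $\xi_0=-\xi_4$. Indices of arcs, planes and corner edges are taken modulo $4$. With $L_1=L_3=-a/2$ and $L_2=L_4=b/2$, one has
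\begin{equation}\label{eq:ell}
\ell_j(P)=2(P[\xi_j]-L_j),\qquad 2\sqrt2\,P[\xi_j,\xi_{j+1}]=\ell_j+\ell_{j+1}-t+b-a .
\end{equation}

\subsection{$S$-holomorphic functions and Kadanoff--Ceva fermions}\label{sub:KC}
The facts recalled here are in \cite[Section 2]{Che}; see also \cite{CCK}. Let $c'$ follow $c$ counterclockwise along a quad, with interior angle $2\phi$ between them. We \emph{transport} a lift of $c$ to the lift of $c'$ for which
\[
\arg\nabla\lambda_{c'}=\arg\nabla\lambda_c+\phi .
\]
Transport around a quad, or around an interior vertex, reverses the sign. A \emph{spinor} is a real function $X$ of lifted edges which changes sign with the lift. The \emph{propagation equation} on a quad $z$ is
\begin{equation}\label{eq:prop}
X(c)=X(c')\cos\theta_z+X(c'')\sin\theta_z .
\end{equation}
Here $c'$ and $c''$ are the edges of $z$ that share with $c$ its black and its white endpoint respectively, and they carry the transported lifts.

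The solutions of \eqref{eq:prop} on $z$ are exactly the spinors $X(c)=\lambda_c(F(z))$ with $F(z)\in\C$. A solution on a union of quads thus defines a function $F$ on quads, which is called \emph{$s$-holomorphic}. It also has a primitive $H$ on vertices, with $H(v^\bullet)-H(v^\circ)=X(c)^2$. For the constant function $F=\xi_j$, this primitive is $\ell_j/2$.

For an Ising model on the sphere, write $\sigma$ for spins, $\mu$ for disorders at black vertices, and $\chi_c=\mu_{v^\bullet}\sigma_{v^\circ}$. Given a black vertex $v_0^\bullet$ and a white vertex $v_0^\circ$, the Kadanoff--Ceva fermion $\E[\chi_c\mu_{v_0^\bullet}\sigma_{v_0^\circ}]$ solves \eqref{eq:prop} on every quad. It changes sign around every quad and around every vertex other than $v_0^\bullet$ and $v_0^\circ$. These identities are local, and remain valid if the graph has loops or leaves.

\begin{lemma}\label{lem:sign}
Let $X$ solve \eqref{eq:prop} on a quad. Let $c,c'$ be its two edges at a vertex $v$, with transported lifts, and let $\tilde v$ be the opposite vertex. Suppose that $X(c)X(c')\le0$ and that the two values are not both zero. Then $H(\tilde v)<H(v)$ if $v$ is white, and $H(\tilde v)>H(v)$ if $v$ is black.
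\end{lemma}

\begin{proof}
Let $\tilde c$ join $\tilde v$ to the other end of $c$. By \eqref{eq:prop}, $X(c)=\alpha X(c')+\beta X(\tilde c)$ with $\alpha,\beta\in(0,1)$. Hence $|X(\tilde c)|=(|X(c)|+\alpha|X(c')|)/\beta>|X(c)|$.
\end{proof}

\subsection{Monotonicity and subdivisions}
By the Griffiths inequalities, $\E[\sigma_1\sigma_3]$ can only increase when couplings are added or spins are merged. It does not depend on a coupling that lies on no self-avoiding path from $\sigma_1$ to $\sigma_3$. We also need a geometric form of the series and parallel laws.

\begin{lemma}\label{lem:subdivide}
Suppose that two opposite vertices of a quad lie strictly on different sides of a plane $\Pi\subset\R^{2,1}$. Then the quad can be split in two by a new vertex of their colour, lying on $\Pi$ and joined to the other two vertices. The law of the original spins is unchanged.
\end{lemma}

\begin{proof}
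Say the two vertices are the white ones, $v^\circ_0$ and $v^\circ_1$. Let $\lambda_{kl}$ be the form of the edge $(v_k^\bullet v_l^\circ)$. For suitable lifts, \eqref{eq:prop} says that $(\lambda_{01},\lambda_{11})$ is the image of $(\lambda_{00},\lambda_{10})$ under a hyperbolic rotation of angle $\kappa$, where $e^{-\kappa}=\tanh J_z$.

For $0<\kappa'<\kappa$, let $(\lambda_0,\lambda_1)$ be the image under the rotation of angle $\kappa'$. The point $\Gamma_{v_0^\bullet}-\lambda_0^2=\Gamma_{v_1^\bullet}-\lambda_1^2$ moves continuously from $v_0^\circ$ to $v_1^\circ$, so it lies on $\Pi$ for some $\kappa'$. The two new quadrilaterals satisfy \eqref{eq:prop} with parameters $\kappa'$ and $\kappa-\kappa'$. Hyperbolic rotations preserve determinants, so both are simple and positively oriented. Therefore they tile the original quad. Their couplings satisfy the series law $\tanh J_z=\tanh J'\tanh J''$. For black vertices, the same argument gives the parallel law $J_z=J'+J''$.
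\end{proof}

\section{The hodograph transform and proof of Theorem \ref{thm:comparison}}

In this section $\Omega$ is inscribed in $T$. A vertex that the boundary visits several times is counted once for each visit, so that $\Omega$ is a closed disc.

\subsection{The four-point observable in an inscribed domain}
Apply Lemma \ref{lem:sign} to the constant function $F=\xi_j$ at an anchor of $A_j$. By Definition \ref{def:inscribed}, every edge $c$ at this anchor has $\lambda_c(\xi_j)\ne0$, and transport around the anchor inside $\Omega$ preserves the sign of $\lambda_c(\xi_j)$. The lift with $\lambda_c(\xi_j)>0$ is called \emph{positive along $A_j$}.

\begin{lemma}\label{lem:turning}
At each non-anchor vertex of $A_j$, transport inside $\Omega$ sends the positive lift of the incoming boundary edge to the negative lift of the outgoing one. Moreover, $\lambda_{c_j}(\xi_j)\lambda_{c_j}(\xi_{j+1})>0$ for $j=1,\dots,4$.
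\end{lemma}

\begin{proof}
Let $N$ be the number of non-anchor vertices. The boundary has $2N+4$ vertices, so its interior half-angles add up to $(N+1)\pi$. Transport a lift once along the boundary, following $\arg\nabla\lambda$ continuously. Along $A_j$, define an integer $k$ by
\[
|\arg\nabla\lambda-\arg\xi_j-k\pi|<\pi/2 .
\]
During the full turn, $\arg\nabla\lambda$ increases by $(N+1)\pi$ and $\arg\xi_j$ by $\pi$. Hence $k$ increases by $N$.

On the other hand, $k$ is unchanged at an anchor. It increases by at most $1$ at a non-anchor vertex, where the half-angle is less than $\pi$. It cannot increase at a corner edge, where $\xi_j$ is replaced by $\xi_{j+1}$. So $k$ increases at every non-anchor vertex and is unchanged at every corner edge.
\end{proof}

In particular, the angle of $\Omega$ at a non-anchor vertex of $A_j$ contains the unique direction in which an edge would have $\lambda(\xi_j)=0$. Such a vertex is therefore visited only once by $A_j$.

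From now on $c_j$ carries the lift that is positive on $\xi_j$ and $\xi_{j+1}$, and we write $X_j=X(c_j)$. A solution $X$ of \eqref{eq:prop} in $\Omega$ is \emph{admissible} if, at each non-anchor vertex, it takes the same value on the positive lifts of the two boundary edges. Write $\rho=\rho(\Omega)\in(0,1)$.

\begin{lemma}\label{lem:observable}
There are admissible solutions, depending affinely on $\tau\in\R$, with
\begin{equation}\label{eq:family}
(X_1,X_2,X_3,X_4)=(\rho+\tau,\ 1+\rho\tau,\ 1-\rho\tau,\ \rho-\tau).
\end{equation}
\end{lemma}

\begin{proof}
Glue together the two boundary edges at each non-anchor vertex. Then glue $c_1$ to $c_4$ and $c_2$ to $c_3$. The resulting sphere carries the Ising model of Definition \ref{def:inscribed}, and all the anchors of $A_2$ and $A_4$ have become a single black vertex $o$. For $k=1,3$, let $X^{(k)}(c)=\E[\chi_c\mu_o\sigma_k]$. These fermions change sign around each non-anchor vertex, so they are admissible by Lemma \ref{lem:turning}. Their absolute values on $(c_1,\dots,c_4)$ are $(\rho,1,1,\rho)$ for $k=3$, and $(1,\rho,\rho,1)$ for $k=1$.

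It remains to find the signs. At any vertex other than $o$ and $\sigma_k$, either $X^{(k)}$ vanishes on all incident quads, or Lemma \ref{lem:sign} applies in one of them. Hence the primitive of $X^{(k)}$ attains its minimum at $\sigma_k$ and its maximum at $o$. By Lemma \ref{lem:sign} again, $X^{(k)}$ keeps a constant sign on positive lifts along each of $A_2$, $A_4$ and $A_k$.

The positive lift of $c_4$ along $A_1$ is opposite to the chosen one, because $\xi_5=-\xi_1$. Up to global signs, the corner values are therefore $(\rho,1,1,\rho)$ and $(1,\rho,-\rho,-1)$. Take $X=X^{(3)}+\tau X^{(1)}$.
\end{proof}

\subsection{Construction of the hodograph}
Let $S_j$ be the closed sector between $\xi_j$ and $\xi_{j+1}$. The sectors $S_1,\dots,S_4$ fill the closed upper half-plane $\overline{\mathbb H}$. Near the ray $\R_+\xi_j$ we use the coordinates $p=(s+in)\xi_j$. The \emph{jump} of a function $u$ across this ray is $\partial_nu(s,0^+)-\partial_nu(s,0^-)$.

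\begin{prop}\label{prop:hodograph}
There are numbers $H_2,H_4>0>H_3$ with
\begin{equation}\label{eq:rho-from-H}
2\operatorname{artanh}\rho(\Omega)=\operatorname{arsinh}\sqrt{H_2/|H_3|}+\operatorname{arsinh}\sqrt{H_4/|H_3|},
\end{equation}
and two continuous functions $u^\circ,u^\bullet$ on $\overline{\mathbb H}$. These functions are $C^1$ on each $S_j$, consist of finitely many quadratic polynomials on polygonal pieces, and have the following properties for $\star\in\{\circ,\bullet\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The quadratic part of each piece of $u^\circ$ is at least $\Gamma_v$, and that of each piece of $u^\bullet$ is at most $\Gamma_v$, for some vertex $v$ of $\Omega$ depending on the piece.
\item On the real line, $u^\star(s)=L_1s^2$. For $j=2,3,4$ there is $s_j^*\ge0$ such that the jump of $u^\star$ at $s\xi_j$ vanishes for $0<s<s_j^*$, and
\[
u^\star(s\xi_j)=L_js^2+2s\mathbf 1_{j=3}+H_j\qquad\text{for }s\ge s_j^* .
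\]
\item Let $\star$ be the colour of $j\in\{2,3,4\}$. Then $\eps_j$ times the jump of $u^\star$ across $\R_+\xi_j$ is non-negative. The pieces bordering this ray have quadratic parts of the form $\Gamma_v$.
\item Let $v_j^\star$ be the endpoint of $c_j$ of colour $\star$. On $S_j$, outside a compact set,
\[
u^\star(p_1\xi_j+p_2\xi_{j+1})=2\Gamma_{v_j^\star}[\xi_j,\xi_{j+1}]\,p_1p_2+f_1(p_1)+f_2(p_2),
\]
where $f_1$ and $f_2$ are $C^1$ functions on $\R_+$.
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1--3, $X$ is any admissible solution with all $X_j\ge0$, and $F$ is the associated $s$-holomorphic function.

\smallskip
\textbf{Step 1: A polynomial for each vertex.}
Define polynomials $q_v$ with quadratic parts $\Gamma_v$ by
\begin{equation}\label{eq:q}
q_{v^\bullet}-q_{v^\circ}=(\lambda_c-X(c))^2\qquad\text{on each edge }c=(v^\circ v^\bullet).
\end{equation}
On a quad $z$, the right-hand side is $(\Gamma_{v^\bullet}-\Gamma_{v^\circ})[p-F(z)]$. So the definition is consistent, and the $q_v$ are unique up to a common affine function. Let $D_c$ be the line $\{\lambda_c=X(c)\}$.

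Fix an arc $A_j$. Let $c,c'$ be the incoming and outgoing edges at its $k$-th non-anchor vertex. Their other endpoints both lie on $\Pi_j$, so by \eqref{eq:rankone} their positive lifts are
\[
\lambda_c=\beta(s+\alpha n),\qquad\lambda_{c'}=\beta(s+\alpha'n)
\]
with the same $\beta>0$. By Lemma \ref{lem:turning}, the half-angle at this vertex is $\pi+\arctan\alpha'-\arctan\alpha$. It is less than $\pi$, so $m_k:=\beta^2(\alpha-\alpha')>0$. By admissibility, $D_c$ and $D_{c'}$ meet the line $\R\xi_j$ at the same point $s_k\xi_j$. If $v$ and $\tilde v$ are the anchors before and after this vertex, then \eqref{eq:q} gives
\begin{equation}\label{eq:anchors}
q_{\tilde v}-q_v=2\eps_jm_k(s-s_k)\,n+\mathrm{const}\cdot n^2 .
\end{equation}
In particular, all anchors of $A_j$ have the same restriction to $\R\xi_j$. We denote it by
\[
g_j(s)=L_js^2+2I_js+H_j .
\]
We complete the list $s_1,\dots,s_{N-1}$ with the parameters $s_0$ and $s_N$ of the points where $D_{c_{j-1}}$ and $D_{c_j}$ meet $\R\xi_j$.

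\smallskip
\textbf{Step 2: A cell for each vertex.}
List the lines $D_c$ for the edges at $v$, turning counterclockwise around $v$ inside $\Omega$. If $v$ is an anchor of $A_j$, add $\R\xi_j$ at the end. Let $P_v$ be the closed polygon whose successive sides lie on these lines. Its vertices are the values of $F$ on the quads at $v$ and, when $v$ is on the boundary, points $s_k\xi_j$.

The directions of these lines, taken modulo $\pi$, turn strictly clockwise, by a total of $\pi$ over the cycle. At interior and non-anchor vertices this is the transport rule. At an anchor it also uses the constant sign of $\lambda_c(\xi_j)$.

As a $1$-chain, $P_v$ is the sum of the triangles formed by its first line and two consecutive later lines. In each of these triangles the directions again turn clockwise by a total of $\pi$, so the triangle is positively oriented or reduced to a point. Hence \emph{the winding number $\omega_v$ of $P_v$ is non-negative}.

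Now sum the chains $P_v$. Each edge $c$ other than a corner edge contributes the same segment of $D_c$ to the polygons of its two endpoints, in opposite directions. The two contributions of $c_j$ add up to the segment of $D_{c_j}$ that goes from $\R_+\xi_j$ to $\R_+\xi_{j+1}$. All remaining sides lie on the lines $\R\xi_j$. Therefore, away from finitely many lines,
\begin{equation}\label{eq:partition}
\sum_v\omega_v=\sum_{j=1}^4\mathbf 1_{\Delta_j},\qquad\text{where }\Delta_j=S_j\cap\{\lambda_{c_j}\le X_j\}.
\end{equation}
Thus the \emph{cells} $C_v=\{\omega_v=1\}$ partition the union of the four triangles $\Delta_j$.

\smallskip
\textbf{Step 3: Behaviour along the arcs.}
The polygon of the $k$-th anchor of $A_j$ has one side on $\R\xi_j$, running from $s_{k-1}\xi_j$ to $s_k\xi_j$. We call it the \emph{base}. The other sides are transversal to $\R\xi_j$. So the winding number jumps by $1$ across a generic point of the base, and the cell of the anchor lies immediately to the left of that point. Together with \eqref{eq:partition}, this has two consequences.
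\begin{itemize}
\item For $j=1$, the sequence $s_0,\dots,s_N$ is non-decreasing, since there are no cells in the lower half-plane.
\item For $j=2,3,4$, increasing bases lie in $[0,s_N]$, decreasing bases lie in $[0,s_0]$, and two bases with the same direction do not overlap. Hence $s_j^*:=\min_ks_k\geq0$. The sequence $+\infty,s_0,\dots,s_N,+\infty$ crosses each generic level $s>s_j^*$ exactly twice, first downwards and then upwards.
\end{itemize}

We next express the slopes $I_j$ through the $s_k$. Put $I_0=-I_4$ and $X_0=X_4$. Take the linear parts in \eqref{eq:q} at $c_{j-1}$ and $c_j$, and in \eqref{eq:anchors} along $A_j$. Since $\xi_{j-1}+\xi_{j+1}=\sqrt2\,\xi_j$, this gives
\begin{equation}\label{eq:W}
\begin{aligned}
W_j&:=\eps_j\big(\sqrt2I_j-I_{j-1}-I_{j+1}\big)\\
&\phantom{:}=X_{j-1}\lambda_{c_{j-1}}(\xi_{j-1})+\frac1{\sqrt2}\sum_{k=1}^{N-1}m_ks_k+X_j\lambda_{c_j}(\xi_{j+1}),\qquad j=1,2 .
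\end{aligned}
\end{equation}
For $j=1$ the first term equals $-X_4\lambda_{c_4}(\xi_4)$.

\smallskip
\textbf{Step 4: Choice of the observable.}
Consider the family \eqref{eq:family}. At $\tau=\rho$ we have $X_4=0<X_1$. Then $s_0=0$ on $A_1$, all the $s_k$ are non-negative, and $W_1>0$. At $\tau=-\rho$ we have $X_1=0<X_4$, and in the same way $W_1<0$. Fix $\tau\in(-\rho,\rho)$ with $W_1=0$.

All the $X_j$ are now positive, so $W_2>0$. Multiply $X$ by the factor $\gamma>0$ that makes $W_2=1$. Choose the common affine function so that $I_1=I_2=H_1=0$. Then \eqref{eq:W} gives
\[
(I_1,I_2,I_3,I_4)=(0,0,1,0).
\]
Evaluating \eqref{eq:q} at $p=0$ on the corner edges, we get
\[
H_2=\gamma^2(\rho+\tau)^2,\qquad H_4=\gamma^2(\rho-\tau)^2,\qquad H_3=-\gamma^2(1-\rho^2)(1-\tau^2).
\]
The two terms on the right of \eqref{eq:rho-from-H} are therefore $\operatorname{artanh}\rho\pm\operatorname{artanh}\tau$, which proves \eqref{eq:rho-from-H}.

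\smallskip
\textbf{Step 5: Gluing.}
On the triangles $\Delta_j$, set $u^\circ=u^\bullet=\sum_v\omega_vq_v$. This function equals $q_v$ on $C_v$. Across a generic point of a line, it changes by the sum of the terms $\pm q_v$ over the sides of polygons passing through that point. The two sides attached to an edge $c$ contribute $\pm(\lambda_c-X(c))^2$, which vanishes to second order on $D_c$. Hence the function is $C^1$ inside the union of the triangles, except on the bases. For the same reason, on the outer side of $\Delta_j$ it has the same value and gradient as $q_{v_j^\circ}$ and $q_{v_j^\bullet}$.

On $S_j\setminus\Delta_j$, decompose $p=p^\circ+p^\bullet$ along the two sides of $S_j$. Here $p^\circ$ is the component along the side of odd index, and $p^\bullet$ the component along the side of even index. Set
\begin{equation}\label{eq:extension}
u^\circ(p)=q_{v_j^\circ}(p)+\big(\lambda_{c_j}(p^\bullet)-X_j\big)_+^2,\qquad
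u^\bullet(p)=q_{v_j^\bullet}(p)-\big(\lambda_{c_j}(p^\circ)-X_j\big)_+^2 .
\end{equation}
The added terms are $C^1$ and vanish on $\Delta_j$, so both functions are $C^1$ on $S_j$. By \eqref{eq:q}, on each of the two rays beyond $\Delta_j$ they agree with the polynomials of the anchors of the corresponding arc. Properties (a) and (d) are immediate.

The bases of $A_1$ and the extensions cover the real line, where therefore $u^\star=g_1$. For $j=2,3,4$, there is no base below $s_j^*$. Above $s_j^*$, Step 3 shows that each side of the ray is bordered by the cell of an anchor of $A_j$ or by an extension. Both sides thus equal $g_j$ there. This proves continuity and (b).

Finally, let $\star$ be the colour of $j$. Since the $X_i$ are positive, the added terms in \eqref{eq:extension} vanish near $\R_+\xi_j$. So the extensions of $u^\star$ bordering this ray are the polynomials of the first and last anchors of $A_j$. At a generic $s>s_j^*$, we then have $u^\star=q_v$ on the side $n<0$ and $u^\star=q_{\tilde v}$ on the side $n>0$, where $v$ and $\tilde v$ are the anchors of the downward and upward crossings of the level $s$. All the $s_k$ between them are smaller than $s$. By \eqref{eq:anchors}, the jump is $2\eps_j\sum m_k(s-s_k)$, summed over these $k$. This proves (c).
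\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Let $u$ be the function $u^\bullet$ of $\Omega$, let $u'$ be the function $u^\circ$ of $\Omega'$, and put $w=u'-u$. We show that $w\le0$ on $\overline{\mathbb H}$. By Proposition \ref{prop:hodograph}(b), this gives $H'_j\le H_j$ for $j=2,3,4$. The right-hand side of \eqref{eq:rho-from-H} is increasing in each $H_j$, so the theorem follows.

\smallskip
\textbf{Step 1: Behaviour at infinity.}
At the white end of $c_j'$ we have $\ell_j+\ell_{j+1}\le0$. At the black end of $c_j$ we have $\ell_j+\ell_{j+1}\ge0$. By (iii) and \eqref{eq:ell}, $P[\xi_j,\xi_{j+1}]$ is strictly smaller at the former point than at the latter. By property (d), on $S_j$ and outside a compact set,
\[
w=-\beta p_1p_2+f_1(p_1)+f_2(p_2)\qquad\text{with }\beta>0 .
\]
By (b), $w$ is eventually constant on each ray. So $f_1$ and $f_2$ are eventually constant, hence bounded and Lipschitz. Thus $w$ is bounded above.

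Moreover $w=0$ on $\R$. For large $p_1$ this gives $w\le(C-\beta p_1)p_2\le0$ in $S_1$, and the symmetric statement holds in $S_4$. It follows that for each $\epsilon>0$, we have $w\le\epsilon\Im p$ on $\R$ and outside a compact set.

\smallskip
\textbf{Step 2: There is no interior maximum.}
Suppose that $w$ is positive somewhere. By Step 1, there is a non-empty open set of linear forms $\psi$ for which $w-\psi$ has a local maximum in the open half-plane. Recall that $w$ has finitely many quadratic pieces and is $C^1$ on each sector. Unless $\psi$ belongs to a certain finite union of lines, one of the following therefore holds at that maximum.
\begin{itemize}
\item The point is interior to a piece of $u$ and to a piece of $u'$, and the Hessian of $w$ is negative definite.
\item It is a generic point of a ray $\R_+\xi_j$ with $j\in\{2,3,4\}$. There, $\partial_s^2w<0$ and the jump of $w$ is strictly negative.
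\end{itemize}

In the first case, (a) gives vertices $v$ of $\Omega$ and $v'$ of $\Omega'$ such that $\Gamma_v-\Gamma_{v'}$ is positive definite. This contradicts (i).

In the second case, suppose that $j=3$. By (c), the jump of $u'$ is non-negative, so the jump of $u$ is non-zero. By (b), $\partial_s^2u=2L_3$. By (c) and (ii), $\partial_s^2u'=2\Gamma_{v'}[\xi_3]\ge2L_3$ for some vertex $v'$ of $\Omega'$. Hence $\partial_s^2w\ge0$, a contradiction.

If $j=2$ or $4$, the jump of $u$ is non-positive, so the jump of $u'$ is non-zero. In the same way, $\partial_s^2u'=2L_j\ge\partial_s^2u$, which is again a contradiction.
\end{proof}

\section{From the comparison principle to Theorems \ref{thm:flat} and \ref{thm:general}}\label{sec:universality}

\subsection{Construction of inscribed domains}
We say that $\cS$ \emph{fits $T$ at scale $\delta$} if it covers $B$, has mesh at most $\delta$, and satisfies $-a+6\delta\le\cQ\le b-6\delta$ on $B$.

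\begin{prop}\label{prop:inscribe}
If $\cS$ fits $T$ at scale $\delta$, then some subdivision of $\cS$ contains domains $\Omega^-$ and $\Omega^+$ inscribed in $T$, such that
\begin{align*}
t\le b-|y|\ \text{ on }\Omega^-,&\qquad \rho(\Omega^-)\le\rho_\cS(T_{3\delta}),\\
t\ge |x|-a\ \text{ on }\Omega^+,&\qquad \rho(\Omega^+)\ge\rho_\cS(T_{-3\delta}).
\end{align*}
The subdivision changes $\cQ$ by at most $\delta$.
\end{prop}

\begin{proof}
We only consider quads contained in $B$, and put $r=a+b$.

\smallskip
\textbf{Step 1: Subdivision.}
Apply Lemma \ref{lem:subdivide} to white vertices with the planes $\Pi_1,\Pi_3$, and then to black vertices with $\Pi_2,\Pi_4$. Afterwards no quad has its two vertices of the colour of $j$ strictly on different sides of $\Pi_j$. The old and new origami maps are $1$-Lipschitz and agree on the old edges, so they differ by at most $\delta$.

Let $O_j\subset B$ be the set above which the new surface satisfies $\eps_j\ell_j<0$. Then
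\[
B\cap\{x<-r+5\delta\}\subset O_1\subset\{x<-5\delta\}.
\]
Since $\cQ+x$ is non-decreasing in $x$, each point of $O_1$ is joined to the left side of $B$ by a horizontal segment in $O_1$. The analogous statements hold for $O_2,O_3,O_4$ and the bottom, right and top sides. We number the sides of $B$ accordingly.

Call a quad \emph{$j$-bad} if it meets $O_j$. By the same monotonicity, such a quad has a vertex of the colour of $j$ in $O_j$. So $\eps_j\ell_j\le0$ at both of its vertices of that colour.

\smallskip
\textbf{Step 2: Definition of the domains.}
Let $F_2$ and $F_4$ be the sets of all $2$-bad and all $4$-bad quads. Connect two of the remaining $1$-bad quads when they share a white vertex, and let $F_1$ be the cluster that covers the point $(-r+3\delta,0)$. Define $F_3$ symmetrically. Remove $F_1,\dots,F_4$, and take the component of the origin in the interior of what is left. Its quads form $\Omega^-$. To define $\Omega^+$, exchange the roles of odd and even indices, and of the two colours. We check that $\Omega^-$ is inscribed; the proof for $\Omega^+$ is the same.

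The removed quads cover a circuit around the origin at distance at least $2\delta$ from $\partial B$. To build it, follow the lines $x=\pm(r-3\delta)$ from the horizontal axis until they touch $F_2$ and $F_4$, and close up through $O_2$ and $O_4$. Hence every boundary edge of $\Omega^-$ borders a removed quad.

Give the label $j$ to a boundary vertex if it has the colour of $j$ and belongs to a quad of $F_j$. Every boundary edge has a labelled endpoint. All four labels occur, as one sees by leaving the origin along segments close to the four half-axes.

A vertex with label $j$ is joined to side $j$ of $B$ by a curve that avoids the interior of $\Omega^-$. For even $j$, this curve runs through a quad of $F_j$ and then vertically in $O_j$. For odd $j$, it runs through quads and white vertices of $F_j$ and then along the horizontal axis. Curves with different labels are disjoint. So $\Omega^-$ is simply connected, and the labels form four blocks in the cyclic order $1,2,3,4$. Since every boundary edge has a labelled endpoint, consecutive blocks are separated by a single edge. This defines the arcs $A_j$, whose anchors are the labelled vertices.

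A quad of $\Omega^-$ at an anchor of $A_j$ is not $j$-bad, for otherwise it would belong to $F_j$. So $\eps_j\ell_j\ge0$ on this quad. The anchor also belongs to a $j$-bad quad, and therefore lies on $\Pi_j$. Thus $\Omega^-$ is inscribed. It contains no $2$-bad or $4$-bad quad, so it satisfies $t\le b-|y|$.

\smallskip
\textbf{Step 3: The two inequalities.}
Each $\ell_j$ varies by at most $2\delta$ on an original quad. So the model that defines $\rho_\cS(T_{3\delta})$ keeps every original quad containing a quad of $\Omega^-$. If such an original quad also contains an anchor of $A_1$ or $A_3$, both of its spins are merged into $\sigma_1$ or $\sigma_3$, and merging the new spins inside it as well changes nothing. The Griffiths inequalities give $\rho(\Omega^-)\le\rho_\cS(T_{3\delta})$.

Now let the $F_j$ refer to $\Omega^+$, and consider the subdivided model that defines $\rho_\cS(T_{-3\delta})$. It has no $2$-bad or $4$-bad quad, and its merged spins lie in $O_1$ and $O_3$. Merge all white vertices of $F_1$ into $\sigma_1$ and all those of $F_3$ into $\sigma_3$. This can only increase the correlation.

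Let $\pi$ be a self-avoiding path from $\sigma_1$ to $\sigma_3$ in the resulting graph. Suppose that $\pi$ contains no crossing of $\Omega^+$ from $A_1$ to $A_3$. Then some black path in $\Omega^+$ joins $A_2$ to $A_4$ and avoids the quads of $\pi$. Extend both paths by curves as in Step 2. We obtain disjoint left-right and top-bottom crossings of $B$, which is impossible.

So $\pi$ contains a crossing of $\Omega^+$, and since it is self-avoiding, it equals this crossing. Couplings outside $\Omega^+$ thus play no role, and $\rho_\cS(T_{-3\delta})\le\rho(\Omega^+)$.
\end{proof}

The slanted edges of $T$ are $\{(\zeta_j(t),t):-a\le t\le b\}$, where $\zeta_j(t)=\pm(a+t)\pm i(b-t)$. Call $t$ a \emph{$j$-th corner height} of $\cS$ if $|\cQ(\zeta_j(t))-t|\le3\delta$.

\begin{cor}\label{cor:compare}
Let $\cS$ and $\cS'$ fit $T$ at scale $\delta$, with $\cQ+2\delta\le\cQ'$ on $B$. Assume that for each $j$, all $j$-th corner heights of $\cS'$ exceed all those of $\cS$. Then
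\[
\rho_{\cS'}(T_{-3\delta})\le\rho_\cS(T_{3\delta}).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:comparison} to the domain $\Omega^-$ of $\cS$ and the domain $\Omega^+$ of $\cS'$. The subdivided origami maps are still ordered, which gives (i). Proposition \ref{prop:inscribe} gives (ii). At an endpoint of the $j$-th corner edge, one of $\ell_j,\ell_{j+1}$ vanishes and the other is at most $2\delta$ in absolute value. If this endpoint has height $t$, its projection is within $2\delta$ of $\zeta_j(t)$. So $t$ is a corner height, which gives (iii).
\end{proof}

\subsection{Concluding arguments}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Edges have length at most $2\eta$, so the mesh is at most $\delta=4\eta$. Let $\cZ$ be a very fine square lattice whose white vertices have height $26\eta$. Both $\cS$ and $\cZ$ fit $T_{-13\eta}$ at scale $\delta$. The corner heights of $\cS$ are at most $13\eta$, and those of $\cZ$ are at least $14\eta$. By the Griffiths inequalities and Corollary \ref{cor:compare},
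\[
\rho_\cS(R)\ \ge\ \rho_\cS(T_{-\eta})\ \ge\ \rho_\cZ(T_{-25\eta}).
\]
The section of $T_{-25\eta}$ at height $26\eta$ is the rectangle with half-sides $a+51\eta$ and $b-51\eta$. Let the mesh of $\cZ$ tend to $0$ and apply Theorem \ref{thm:CS}. This gives the lower bound in \eqref{eq:flat}. For the upper bound, place $\cZ$ at height $-26\eta$ and use $T_{13\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\textbf{Step 1: Existence of approximations.}
Extend $\vartheta$ to a $1$-Lipschitz function on $\C$ and fix $\epsilon\in(0,1)$. Place a black vertex at each $v\in\epsilon^2\mathbb Z^2$, at height $t_v=(1-\epsilon)\vartheta(v)$, and put
\[
\Psi(\zeta)=\max_v\big(t_v-|\zeta-v|\big).
\]
The regions where the maximum is attained form an additively weighted Voronoi diagram. The region of $v$ contains $v$ in its interior and is star-shaped about $v$. It lies within distance $2\epsilon$ of $v$, because
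\[
t_v-|\zeta-v|\le(1-\epsilon)\vartheta(\zeta)-\epsilon|\zeta-v|
\quad\text{and}\quad
\Psi(\zeta)\ge(1-\epsilon)\vartheta(\zeta)-2\epsilon^2 .
\]
Take the vertices of the diagram as white vertices, at height $\Psi$, and join each $v$ to the vertices of its region. Each edge of the diagram then lies in one simple quadrilateral, whose four sides are light-like. This is an $s$-embedding with mesh at most $4\epsilon$ and with $\|\cQ-\vartheta\|_\infty=O(\epsilon)$ on $B$.

\smallskip
\textbf{Step 2: Convergence.}
Let $\rho^-(h)$ and $\rho^+(h)$ be the infimum and the supremum of the limit points of $\rho_{\cS_n}(T_h)$, over all sequences $\cS_n\to\vartheta$. Both lie in $(0,1)$. To see this, apply Corollary \ref{cor:compare} with square lattices placed slightly above $\max\vartheta$ and slightly below $\min\vartheta$.

Put $f_j(t)=\vartheta(\zeta_j(t))-t$. For $h\in\mathcal I$ we have $f_j(-a)>h>f_j(b)$. Moreover, $h$ is regular when each equation $f_j(t)=h$ has a unique solution $t_j(h)$. If $h<h'$ are both regular, the intermediate value theorem gives $t_j(h')<t_j(h)$.

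Let $\cS_n\to\vartheta$ and $\cS'_n\to\vartheta$, with meshes at most $\delta_n\to0$. Translate their origami maps to
\[
\cQ_n-h-3\delta_n\qquad\text{and}\qquad \cQ_n'-h'+3\delta_n .
\]
For large $n$ both fit $T$, and the first exceeds the second by more than $2\delta_n$. Their corner heights converge to $t_j(h)$ and $t_j(h')$ respectively. Corollary \ref{cor:compare} therefore gives
\begin{equation}\label{eq:sandwich}
\rho_{\cS_n}(T_h)\le\rho_{\cS'_n}(T_{h'})
\end{equation}
for large $n$, so $\rho^+(h)\le\rho^-(h')$. The open intervals $(\rho^-(h),\rho^+(h))$, for regular $h$, are thus pairwise disjoint. Only countably many of them are non-empty. This proves (a), with $\rho_\vartheta=\rho^-$.

\smallskip
\textbf{Step 3: The rate.}
Since $|\zeta_j'|=\sqrt2$, the hypothesis of (b) makes each $f_j$ decrease with slope at most $-c<0$. So every $h\in\mathcal I$ is regular. Let $\eta_n=\delta_n+\|\cQ_n-\vartheta\|_\infty$, and let $\cS'$ be any approximation of $\vartheta$ which is at least as accurate. The proof of \eqref{eq:sandwich} then applies to $\cS_n$ and $\cS'$, in either order, as soon as $h'-h\ge C\eta_n$, where $C$ depends only on $c$. Letting $\cS'\to\vartheta$, we get
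\[
\rho_\vartheta(h-C\eta_n)\ \le\ \rho_{\cS_n}(T_h)\ \le\ \rho_\vartheta(h+C\eta_n)
\]
for large $n$. The monotone function $\rho_\vartheta$ is differentiable almost everywhere, which proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Che} D. Chelkak, \emph{Ising model and s-embeddings of planar graphs}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:2006.14559.

\bibitem{CCK} D. Chelkak, D. Cimasoni, A. Kassel, \emph{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. Henri Poincar\'e D 4 (2017).

\bibitem{CHI} D. Chelkak, C. Hongler, K. Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. 181 (2015).

\bibitem{CIM} D. Chelkak, K. Izyurov, R. Mahfouf, \emph{Universality of spin correlations in the Ising model on isoradial graphs}, Ann. Probab. 51 (2023).

\bibitem{CS} D. Chelkak, S. Smirnov, \emph{Universality in the 2D Ising model and conformal invariance of fermionic observables}, Invent. Math. 189 (2012).

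\bibitem{CW} D. Chelkak, Y. Wei, \emph{Strong RSW estimates for the FK-Ising model on s-embeddings}, arXiv:2610.11990.

\bibitem{CD} D. Cimasoni, H. Duminil-Copin, \emph{The critical temperature for the Ising model on planar doubly periodic graphs}, Electron. J. Probab. 18 (2013).

\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{LPS} L. Levine, W. Pegden, C. K. Smart, \emph{Apollonian structure in the Abelian sandpile}, Geom. Funct. Anal. 26 (2016).

\bibitem{Lis} M. Lis, \emph{Circle patterns and critical Ising models}, Comm. Math. Phys. 370 (2019).

\bibitem{MahRSW} R. Mahfouf, \emph{Crossing estimates for the Ising model on general s-embeddings}, arXiv:2309.08470.

\bibitem{MahSpin} R. Mahfouf, \emph{Universality of Ising spin correlations on critical doubly-periodic graphs}, arXiv:2510.25019.

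\bibitem{MahQC} R. Mahfouf, \emph{From the planar Ising model to quasiconformal mappings}, arXiv:2512.20361.

\bibitem{Park} S. C. Park, preprint on the convergence of FK-Ising interfaces on maximal s-embeddings (2025), as described in \cite{MahQC,CW}.

\bibitem{Smi} S. Smirnov, \emph{Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model}, Ann. of Math. 172 (2010).

\bibitem{Sve} V. \v{S}ver\'ak, \emph{On Tartar's conjecture}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\end{thebibliography}

\end{document}
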